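# Delaunay graphs are spanners in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Delaunay graph of every finite set in $\mathbb R^d$ has stretch factor at most $\frac\pi2\sqrt d$. We also construct sets in general position whose stretch factors approach or exceed $\frac\pi2\sqrt{d-1}$. The upper bound is achieved in expectation by a randomized local routing algorithm. The same two bounds hold for the skeleta of polytopes inscribed in a sphere. For simplicial polyhedra inscribed in a sphere in $\mathbb R^3$, we show that the worst-case stretch factor is exactly $\pi/\sqrt2$.

## 1. Introduction

The *stretch factor* of a geometric graph is the maximum, over distinct vertices $s,t$, of the length of a shortest $s$–$t$ path divided by the Euclidean distance $|st|$.

For a finite set $P\subset\mathbb R^d$, let $V_p$ be the closed Voronoi cell of $p\in P$. The *Delaunay graph* $\mathrm{Del}(P)$ joins $p$ and $q$ when $F_{pq}=V_p\cap V_q$ has dimension $d-1$. It is contained in every Delaunay triangulation of $P$, and in general position it is the edge graph of the unique one.

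Let $T_d$ be the supremum of the stretch factors of Delaunay graphs in $\mathbb R^d$. Let $I_d$ be the supremum for the skeleta (edge graphs) of simplicial $d$-polytopes whose vertices lie on a sphere.

### Previous results

**The plane.** Dobkin, Friedman and Supowit [10] proved in 1987 that planar Delaunay triangulations have stretch factor at most about $5.08$. The bound was lowered to $2.42$ by Keil and Gutwin [12], to $1.998$ by Xia [15], and recently to $1.5949$ by Mo, Cheng and Ding [13]. Chew [9] gave the lower bound $\pi/2$, and the best lower bound is $1.5932$, due to Xia and Zhang [16].

**Higher dimensions.** To my knowledge, it was open whether $T_d$ is finite for any $d\ge3$. For $n$ points, the minimum spanning tree gives the bound $n-1$. Aronov et al. [1, §3.2] list constant dilation among the properties of the Delaunay triangulation that "do not generalize" to $d\ge3$, but give no example for it.

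Average-case results are known. De Castro and Devillers [8] showed that the Voronoi path in a Poisson process has expected stretch $\sqrt{2d/\pi}+O(d^{-1/2})$. Edelsbrunner and Nikitenko [11] computed its distortion in more general mosaics, averaged over placements of the curve. These results do not bound the distance between a prescribed pair in an arbitrary set.

**Inscribed polyhedra.** Raghavan suggested in 1987 that $I_3$ is finite (see [6, 10]). Bose, Pratt and Smid [7] proved this with a bound of about $12.1$. Bose et al. [6] obtained $I_3\le1.998\cdot\pi/2\approx3.138$. Substituting the new planar constant into their argument could give at best $1.5949\cdot\pi/2\approx2.505$.

### New results

Throughout, $d\ge2$.

**Theorem 1.** For every finite $P\subset\mathbb R^d$ and all $s,t\in P$, the graph $\mathrm{Del}(P)$ contains an $s$–$t$ path of length at most $\frac\pi2\sqrt d\,|st|$.

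**Theorem 2.** For every $c<\frac\pi2\sqrt{d-1}$, there is a finite set in general position in $\mathbb R^d$ whose Delaunay triangulation has stretch factor greater than $c$. There is also an inscribed simplicial $d$-polytope whose skeleton has stretch factor greater than $c$.

If $P$ lies on a sphere centred at the origin, its Voronoi cells are the normal cones of $\operatorname{conv}P$. In that case $\mathrm{Del}(P)$ is the skeleton of $\operatorname{conv}P$. Hence
$$\frac\pi2\sqrt{d-1}\;\le\; I_d\;\le\; T_d\;\le\;\frac\pi2\sqrt d .$$
This determines both constants up to an additive $O(d^{-1/2})$. In particular, $2.221<T_3<2.721$. We do not determine $T_d$ exactly, but we do determine $I_3$.

**Theorem 3.** $I_3=\pi/\sqrt2\approx2.2214$.

The proofs of Theorems 1 and 2 are self-contained. Theorem 3 uses one inequality from [6]. Section 5 gives consequences for routing and for sparse subgraphs.

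### The idea

Our argument resembles the principle behind the angle-monotone paths of Bonichon et al. [2, Observation 1]. If every edge of a path makes an angle of at most $\alpha<\pi/2$ with a fixed direction, then its length is at most $\sec\alpha$ times its progress in that direction, and the progress telescopes.

Our argument differs from this principle in two ways.

1. The reference direction is the tangent of a guiding curve. We walk through the Voronoi cells met by the curve, as [10] does for a segment. Every edge then makes positive progress.
2. The curve is random, and the angle condition is required only on average. The divergence theorem bounds a weighted mean of $\sec^2\alpha$, at the cost of a factor $d$.

Randomly perturbed Voronoi walks were used for lattices by Bonifas and Dadush [4]. Our lower bound combines Chew's nearly cocircular example [9] with higher-dimensional staircases resembling those that are extremal for angle-monotone paths.

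## 2. Proof of Theorem 1

After a similarity, $s=-u$ and $t=u$ with $|u|=1$. We construct a random $s$–$t$ walk of expected length at most $\pi\sqrt d$.

### 2.1 The guiding curve

For $0<\theta<\pi$, put
$$z(\theta)=\frac1{\sin\theta}\int_0^\theta(\pi-2\phi)\sin\phi\,d\phi,\qquad y=1+z .$$
The integrand is positive on $(0,\pi/2)$ and antisymmetric about $\pi/2$. So $z>0$, and $z$ extends smoothly to $[0,\pi]$ with $z(0)=z(\pi)=0$. Differentiating $z'+z\cot\theta=\pi-2\theta$ gives
$$y''+y'\cot\theta=\frac{z}{\sin^2\theta}-2. \tag{1}$$

Let $\omega$ be a Gaussian vector in $\mathbb R^d$ with mean $0$ and covariance $\frac1d\mathrm{Id}$, and let $\gamma$ be its density. Define
$$\xi(\theta)=-u\cos\theta+\omega\sin\theta,\qquad x(\theta)=\frac{\xi(\theta)}{y(\theta)} .$$
Then $x(0)=s$ and $x(\pi)=t$. Moreover,
$$\xi''=-\xi,\qquad \omega=\xi\sin\theta+\xi'\cos\theta,\qquad \mathbb E|\xi(\theta)|^2=1. \tag{2}$$

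For $0<\theta<\pi$, write
$$k(\theta)=\frac{y(\theta)}{\sin\theta},\qquad \Psi(\theta,a)=\frac{y(\theta)a+u\cos\theta}{\sin\theta}.$$
We have $x(\theta)=a$ if and only if $\omega=\Psi(\theta,a)$. Thus $x(\theta)$ has density $\rho_\theta(a)=k^d\gamma(\Psi(\theta,a))$.

**Lemma 4.** Almost surely, the curve $x$ meets the boundaries of the Voronoi cells at finitely many times $\theta_i$. At each such time it has exactly two nearest sites and crosses their bisector transversally. For each Voronoi facet $F$ with unit normal $\nu$,
$$\mathbb E\sum_{i:\,x(\theta_i)\in F}\frac1{y(\theta_i)\,|\langle x'(\theta_i),\nu\rangle|}\le\int_0^\pi\frac1{y(\theta)}\int_F\rho_\theta\,dA\,d\theta. \tag{3}$$

*Proof.* Let $\Pi$ be the bisector of two sites, with unit normal $\nu$. Differentiating $\Psi(\theta,x(\theta))=\omega$ gives $\partial_\theta\Psi=-kx'$. Hence the restriction of $\Psi$ to $(0,\pi)\times\Pi$ has absolute Jacobian $k^d|\langle x',\nu\rangle|$. By Sard's theorem, almost surely every intersection of the curve with $\Pi$ at a time in $(0,\pi)$ is transversal. The area formula, applied to the regular points in $(0,\pi)\times F$, gives (3).

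The points with at least three nearest sites lie in finitely many flats $E$ of dimension $d-2$. Each set $\Psi((0,\pi)\times E)$ is null, so the curve almost surely avoids these points.

Near $\theta=0$ and $\theta=\pi$, the curve lies in the interior of $V_s$ and of $V_t$, respectively. On the remaining compact interval, its transversal intersections with the bisectors are finite in number. ∎

Let $p=p(\theta)$ be the site nearest to $x(\theta)$. By Lemma 4, its successive values form an $s$–$t$ walk in $\mathrm{Del}(P)$. Let $e_i$ be the jump of $p$ at $\theta_i$, and define the *progress* of that edge as
$$J_i=y(\theta_i)\langle x'(\theta_i),e_i\rangle>0 .$$
By the AM–GM inequality,
$$|e_i|\le\frac{\sqrt d}2\Big(J_i+\frac{|e_i|^2}{d\,J_i}\Big).$$
It therefore suffices to prove
$$\mathbb E\sum_iJ_i+\frac1d\,\mathbb E\sum_i\frac{|e_i|^2}{J_i}\le2\pi. \tag{4}$$

### 2.2 The progress telescopes

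For $q\in P$, put $h(q)=(1-|q|^2)/2$ and
$$f_q(\theta)=\langle\xi,q\rangle+y\,h(q)=\frac y2\big(1+|x|^2-|x-q|^2\big).$$
The function $U=\max_qf_q$ equals $f_{p(\theta)}(\theta)$, and it is continuous and piecewise smooth. Between crossings,
$$U'=\langle\xi',p\rangle+y'h(p),\qquad U''=-\langle\xi,p\rangle+y''h(p).$$

At a crossing from $p$ to $q$, the difference
$$f_q-f_p=y\big(\langle x,q-p\rangle+h(q)-h(p)\big)$$
vanishes and has derivative $J_i$. So $U'$ jumps by $J_i$ at $\theta_i$.

Since $h(s)=h(t)=0$, we have $U=-\langle\xi,u\rangle$ near $0$ and $U=\langle\xi,u\rangle$ near $\pi$. Therefore $U'(0)=U'(\pi)=-\langle\omega,u\rangle$, and
$$\sum_iJ_i=\int_0^\pi\big(\langle\xi,p\rangle-y''h(p)\big)\,d\theta. \tag{5}$$

### 2.3 The angles are controlled on average

Fix $\theta\in(0,\pi)$. On each cell $V_q$, apply the divergence theorem to the field $a\mapsto\rho_\theta(a)\,q$. Gaussian decay justifies this on unbounded cells.

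The outer normal of $V_q$ on $F_{qr}$ is $(r-q)/|qr|$. The two contributions of this facet therefore add up to $-|qr|\int_{F_{qr}}\rho_\theta\,dA$. Since $\nabla\rho_\theta=-d\,k\,\Psi\rho_\theta$, summing over the cells gives
$$\sum_{qr\in\mathrm{Del}(P)}|qr|\int_{F_{qr}}\rho_\theta\,dA=d\,k(\theta)\,\mathbb E\langle\omega,p(\theta)\rangle. \tag{6}$$
In particular, $\mathbb E\langle\omega,p(\theta)\rangle\ge0$.

At a crossing of $F_{qr}$, we have $|e_i|^2/J_i=|qr|/(y|\langle x',\nu\rangle|)$. Combining (3) and (6),
$$\frac1d\,\mathbb E\sum_i\frac{|e_i|^2}{J_i}\le\int_0^\pi\frac{\mathbb E\langle\omega,p\rangle}{\sin\theta}\,d\theta. \tag{7}$$

### 2.4 Adding the two estimates

Write $h=h(p(\theta))$ and
$$H(\theta)=\langle\xi,p\rangle-y''h+\frac{\langle\omega,p\rangle}{\sin\theta}.$$
By (5) and (7), the left side of (4) is at most $\int_0^\pi\mathbb EH\,d\theta$.

Between crossings, we use (2), then (1), and then $U-zh=\langle\xi,p\rangle+h$ to obtain
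$$\begin{aligned}
H&=2\langle\xi,p\rangle-(y''+y'\cot\theta)h+U'\cot\theta\\
&=2\big(\langle\xi,p\rangle+h\big)-\frac{zh}{\sin^2\theta}+\frac{U-1}{\sin^2\theta}+\big((U-1)\cot\theta\big)'\\
&=2+\Big(2+\frac1{\sin^2\theta}\Big)\big(\langle\xi,p\rangle+h-1\big)+\big((U-1)\cot\theta\big)' .
\end{aligned}$$
The middle term of the last line has nonpositive expectation, because $\mathbb E|\xi|^2=1$ and
$$\langle\xi,p\rangle+h-1=\tfrac12\big(|\xi|^2-1-|\xi-p|^2\big).$$
Since $U$ is continuous, it follows for $0<\eta<\pi/2$ that
$$\int_\eta^{\pi-\eta}\mathbb EH\,d\theta\le2\pi+\big(2-\mathbb EU(\eta)-\mathbb EU(\pi-\eta)\big)\cot\eta .$$

Now $\mathbb EU(\eta)\ge\mathbb Ef_s(\eta)=\cos\eta$, and likewise $\mathbb EU(\pi-\eta)\ge\mathbb Ef_t(\pi-\eta)=\cos\eta$. So the last term is at most $2(1-\cos\eta)\cot\eta$, which tends to $0$ with $\eta$.

The function $\mathbb EH$ is the sum of a bounded function and a nonnegative one, so we may let $\eta\to0$. This proves (4), and hence Theorem 1. ∎

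## 3. Proof of Theorem 2

Let $S$ be the unit sphere in $\mathbb R^d$, let $u$ be the first coordinate vector, and put $n=d-1$. We cover $S$ with small patches of a nearly cubic lattice whose main diagonal follows the meridians. A path from $-u$ to $u$ must then climb a staircase, which costs a factor of about $\sqrt n$ over the meridian length $\pi$.

### 3.1 An auxiliary graph

For finite $P\subset S$, let $\Gamma(P)$ join two points if both minimize over $P$ some function
$$G(x)=\lambda x_1^2+\langle\beta,x\rangle,\qquad\lambda\ge0,\quad(\lambda,\beta)\ne(0,0).$$

**Lemma 5.** Suppose every point of $S$ is within distance $r$ of $P$, and let $pq$ be an edge of $\Gamma(P)$. Then there are $o\in S$ and $\lambda\in[0,1]$ with the following property. Writing
$$Q(v,w)=\lambda v_1w_1+(1-\lambda)\langle v,w\rangle,\qquad Q(v)=Q(v,v),$$
both $p$ and $q$ minimize $Q(x-o)$ over $x\in P$, and the minimum is at most $r^2$. Consequently $|p_1-q_1|\le2r$.

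*Proof.* Let $G$ witness the edge, and let $o$ minimize $G$ on all of $S$. Then $\nabla G(o)=-2\kappa o$ for some real $\kappa$, so
$$G(x)-G(o)=\lambda(x_1-o_1)^2+\kappa|x-o|^2\qquad(x\in S).$$

We claim that $\kappa\ge0$. If $o\ne\pm u$, take $x=(o_1,-o_2,\dots,-o_d)$. If $o=\pm u$, then $(x_1-o_1)^2=|x-o|^4/4$, and we let $x\to o$.

Also $(\lambda,\kappa)\ne(0,0)$, since otherwise $\beta=0$ as well. Rescale so that $\lambda+\kappa=1$. The remaining assertions follow from $v_1^2\le Q(v)\le|v|^2$. ∎

**Proposition 6.** For every $L<\pi\sqrt n$, there is a finite set $P\subset S$, containing $\pm u$ and affinely spanning $\mathbb R^d$, such that every path from $-u$ to $u$ in $\Gamma(P)$ is longer than $L$.

We prove this in the next two subsections.

### 3.2 The construction

Fix $\varepsilon\in(0,1)$. The scale $\delta$ is chosen last, and all other choices are independent of it.

**The lattice.** Let $\Lambda\subset\mathbb R^n$ have a basis $g_1,\dots,g_n$ with $|g_i|^2=1+\varepsilon$ and $\langle g_i,g_j\rangle=\varepsilon$ for $i\neq j$. The *level* of $v=\sum k_ig_i$ is $\ell(v)=\sum k_i$. For $v'=\sum k_i'g_i$, we have
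$$\langle v,v'\rangle=\sum_ik_ik_i'+\varepsilon\,\ell(v)\ell(v'). \tag{8}$$
In particular, nonzero lattice vectors have length at least $1$. If $m$ is the unit vector along $\sum g_i$, then
$$\langle v,m\rangle=\sigma\ell(v),\qquad\text{where }\sigma=\sqrt{1/n+\varepsilon}.$$
Let $r_0$ be the covering radius of $\Lambda$, and put
$$D=2r_0+1,\qquad K=\frac{2D}{\sigma\sin\varepsilon}.$$

**The potential.** On $S$, define
$$\theta(x)=\arccos(-x_1),\qquad Z=\{x:\varepsilon\le\theta(x)\le\pi-\varepsilon\},\qquad \Phi=\min\{\max\{\theta,\varepsilon\},\pi-\varepsilon\}.$$
Then $\Phi(u)-\Phi(-u)=\pi-2\varepsilon$, and
$$|\Phi(x)-\Phi(x')|\le\frac{|x_1-x_1'|}{\sin\varepsilon}. \tag{9}$$

**The charts.** For $c\in S$ and $v\in c^\perp$ with $|v|<1$, let
$$\psi_c(v)=v+\sqrt{1-|v|^2}\,c .$$
For $c\in Z$, let $m_c$ be the spherical gradient of $\theta$ at $c$. It is a unit vector, and $v_1=\langle v,m_c\rangle\sin\theta(c)$ for all $v\in c^\perp$.

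Choose $\mu\in(0,1/4)$ so small that
$$9\mu^2K^2\le\frac\varepsilon2,\qquad3\mu K\le\frac{\sigma\sin\varepsilon}2, \tag{10}$$
and, using the compactness of $Z$,
$$|\nabla(\theta\circ\psi_c)(v)-m_c|\le\varepsilon\qquad(c\in Z,\ |v|\le\mu). \tag{11}$$
On the disc $|v|\le2\mu$, the function $\sqrt{1-|v|^2}$ has gradient of norm at most $3\mu$ and Hessian of norm at most $2$. On this disc, $\psi_c$ is $2$-Lipschitz and does not decrease distances.

**The walls.** Choose $d$ linearly independent unit vectors, each within distance $\sigma\sin\varepsilon$ of $u$. For each of them, take a finite family of closely spaced hyperplanes orthogonal to it. Add the two hyperplanes $x_1=\pm1$. Call all these hyperplanes *walls*, and call the components of the complement of their union *boxes*.

Choose the families so that every box meeting $S$ has diameter at most $\mu$. Let $W$ be the number of walls. The walls are nearly orthogonal to $u$ so that the seams between patches offer no shortcut.

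**The points.** In each box $C$ meeting $S$, choose $c\in C\cap S$, with $c\in Z$ if $C$ meets $Z$. Identify $\mathbb R^n$ isometrically with $c^\perp$, sending $m$ to $m_c$ if $c\in Z$.

For $\delta>0$ with $\max(r_0,K)\,\delta\le\mu$, let $P$ consist of:

- for each such box $C$, all points $\psi_c(\delta v)$ with $v\in\Lambda$ that lie in $C$;
- a finite $\delta$-dense subset of the intersection of $S$ with the walls, containing $\pm u$.

Every $x\in S$ is within $D\delta$ of $P$. This is clear if $x$ lies on a wall. Otherwise, in the chart of its box, join $x$ by a segment to a nearest point of $\delta\Lambda$. The image of the segment has length at most $2r_0\delta$, and it either ends at a point of $P$ or meets a wall.

In particular, $P$ affinely spans $\mathbb R^d$ for small $\delta$. By Lemma 5 and (9), every edge $pq$ of $\Gamma(P)$ satisfies
$$|\Phi(q)-\Phi(p)|\le\frac{2D\delta}{\sin\varepsilon}=\sigma K\delta. \tag{12}$$

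### 3.3 All paths are long

**Lemma 7.** For all sufficiently small $\delta$, if $pq$ is an edge of $\Gamma(P)$ and $p$ is farther than $2K\delta$ from every wall, then
$$\Phi(q)-\Phi(p)\le(\sigma+\varepsilon)|pq| .$$

*Proof.* By (12), we may assume $|pq|<K\delta$. We may also assume $\Phi(q)>\Phi(p)$. The short great-circle arc from $p$ to $q$ then lies in one box $C$ and meets $Z$. So the base point $c$ of $C$ lies in $Z$.

Write $p=\psi_c(\delta v_0)$ and $q=\psi_c(\delta(v_0+v))$, where $v_0,v\in\Lambda$ and $1\le|v|\le|pq|/\delta<K$.

Suppose that $\ell(v)\ge2$. Some coefficient $k_i$ of $v$ is then at least $1$. Put $a=g_i$ and $b=v-g_i$. Both have level at least $1$, and (8) gives $\langle a,b\rangle\ge\varepsilon$. In particular, $|a|,|b|<K$. The points
$$p'=\psi_c(\delta(v_0+a)),\qquad q'=\psi_c(\delta(v_0+b))$$
are within $2K\delta$ of $p$. They therefore lie in $C$, and hence in $P$.

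Let $A=p'-p$ and $B=q'-p$. These vectors differ from $\delta a$ and $\delta b$ by multiples of $c$ of length at most $3\mu K\delta$. By (10),
$$\langle A,B\rangle\ge\tfrac12\varepsilon\delta^2,\qquad A_1,\,B_1\ge\tfrac12\delta\sigma\sin\varepsilon .$$
Take $Q$ and $o$ from Lemma 5. Whatever the value of $\lambda$, we get
$$Q(A,B)\ge c_0\delta^2,\qquad\text{where } c_0=\min\{\varepsilon/2,\ (\sigma\sin\varepsilon)^2/4\}.$$

The Hessian bound shows that $w=p'+q'-p-q$ has length at most $2K^2\delta^2$. Expanding the quadratic form and using $Q(q-o)\le D^2\delta^2$,
$$\begin{aligned}
Q(p'-o)+Q(q'-o)&=Q(p-o)+Q(q-o+w)-2Q(A,B)\\
&\le Q(p-o)+Q(q-o)+4DK^2\delta^3+4K^4\delta^4-2c_0\delta^2 .
\end{aligned}$$
For small $\delta$, this contradicts the minimality of $p$ and $q$.

Hence $\ell(v)\le1\le|v|$. By (11),
$$\Phi(q)-\Phi(p)\le\theta(q)-\theta(p)\le\delta\big(\sigma\ell(v)+\varepsilon|v|\big)\le(\sigma+\varepsilon)|pq|.\qquad∎$$

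*Proof of Proposition 6.* Take a path from $-u$ to $u$ in $\Gamma(P)$, of length $L'$, and scan it from the start.

If the current vertex $p$ is farther than $2K\delta$ from every wall, advance one edge and apply Lemma 7.

Otherwise, choose a wall within $2K\delta$ of $p$. Advance to the *last* vertex $q$ of the path that is within $2K\delta$ of this wall. The wall's normal is within $\sigma\sin\varepsilon$ of $u$, so $|p_1-q_1|\le4K\delta+|pq|\,\sigma\sin\varepsilon$. By (9),
$$\Phi(q)-\Phi(p)\le\frac{4K\delta}{\sin\varepsilon}+\sigma|pq| .$$
Then advance one more edge, if one remains, and apply (12).

Each wall is chosen at most once. Summing over the scan gives
$$\pi-2\varepsilon\le(\sigma+\varepsilon)L'+W\Big(\frac4{\sin\varepsilon}+\sigma\Big)K\delta .$$
For small $\delta$, this yields $L'\ge(\pi-3\varepsilon)/(\sigma+\varepsilon)$. That bound tends to $\pi\sqrt n$ as $\varepsilon\to0$. ∎

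### 3.4 General position

Take $P$ from Proposition 6. For $\eta>0$, let $M=\operatorname{diag}(\sqrt{1+\eta},1,\dots,1)$. We claim that every sufficiently small perturbation of $MP$ has its Delaunay graph contained in $\Gamma(P)$, under the natural labelling of the points.

Suppose that $pq$ is a Delaunay edge along a sequence of perturbations converging to $MP$. In the $j$th perturbed set, both endpoints minimize a function $\lambda_j|x|^2+\langle\beta_j,x\rangle$, where $\lambda_j\ge0$ and $\lambda_j^2+|\beta_j|^2=1$. Pass to a subsequential limit $(\lambda,\beta)$. Then $p$ and $q$ minimize over $P$ the function
$$\lambda|Mx|^2+\langle\beta,Mx\rangle=\lambda+\lambda\eta x_1^2+\langle M\beta,x\rangle .$$
So $pq$ is an edge of $\Gamma(P)$. There are finitely many pairs, so the claim follows.

Take $\eta$ small, and then a small perturbation in general position. Distances change by factors arbitrarily close to $1$, so the stretch factor exceeds $L/2$.

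The same limit argument, with $M=\mathrm{Id}$ and $\lambda_j=0$, shows that the convex hull of any sufficiently small perturbation of $P$ has its skeleton contained in $\Gamma(P)$. A generic perturbation within $S$ makes the hull simplicial. This proves Theorem 2. ∎

## 4. Proof of Theorem 3

The lower bound is Theorem 2 with $d=3$. For the upper bound, take a simplicial polyhedron inscribed in the unit sphere $S\subset\mathbb R^3$. Let $s,t$ be vertices at spherical distance $2\varphi\le\pi$. Put $b=\sin\varphi$ and $k=\cos\varphi$, so that $|st|=2b$.

### 4.1 Nearby pairs

Bose et al. [6, §2.2, proof of Theorem 2], using Xia's theorem [15], prove the following.

> In a simplicial polyhedron inscribed in the unit sphere, the skeleton distance between two vertices is at most $1.998$ times their spherical distance.

They assume that no four vertices are coplanar and that no three are coplanar with the centre. These assumptions can be removed by taking limits, since small perturbations preserve the combinatorial type of a simplicial polytope.

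If $\varphi\le\pi/4$, the stretch of the pair is therefore at most $1.998\,\varphi/\sin\varphi<\pi/\sqrt2$. From now on we assume $0\le k\le1/\sqrt2\le b$.

### 4.2 Distant pairs

The guiding curves will be circular arcs from $s$ to $t$. Place $s=(-b,0,k)$ and $t=(b,0,k)$. On the cylinder $\mathbb R\times(\mathbb R/2\pi\mathbb Z)$, define
$$N=\cosh\tau+k\cos\alpha,\qquad X(\tau,\alpha)=\frac{(b\sinh\tau,\ b\sin\alpha,\ k\cosh\tau+\cos\alpha)}N .$$
This is the Mercator parametrization followed by a Möbius transformation. It is a conformal diffeomorphism onto $S\setminus\{s,t\}$, with metric $(b/N)^2(d\tau^2+d\alpha^2)$. The Gauss formulas for this metric give
$$X_{\tau\tau}+X_{\alpha\alpha}=-\frac{2b^2}{N^2}X,\qquad NX_{\tau\tau}+N_\tau X_\tau-N_\alpha X_\alpha=-\frac{b^2}NX. \tag{13}$$

The spherical Voronoi cells of the vertices are separated by great-circle arcs, one for each edge of the polyhedron. For almost every $\alpha$, the curve $\tau\mapsto X(\tau,\alpha)$ avoids the endpoints of these arcs and crosses the arcs transversally. It thus defines an $s$–$t$ walk in the skeleton, whose length we call $L(\alpha)$.

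Write $C=\cos\alpha$. We average $L$ with the weight
$$f(\alpha)=(1+C)(3-C)\ge0 .$$

**The divergence identity.** On the cell of a vertex $p$, let
$$g=g_p=1-\langle p,X\rangle=\tfrac12|X-p|^2 .$$
The function $g$ is continuous and nonnegative. On the flat cylinder, consider the vector field
$$Y=\big(\,3fNg_\tau-fN_\tau g,\quad fNg_\alpha-(f'N+3fN_\alpha)g\,\big).$$
Inside each cell,
$$\operatorname{div}Y=fN(g_{\tau\tau}+g_{\alpha\alpha})+2f(Ng_{\tau\tau}+N_\tau g_\tau-N_\alpha g_\alpha)-\big[fN_{\tau\tau}+(f'N+3fN_\alpha)_\alpha\big]g .$$
By (13), this becomes
$$\operatorname{div}Y=\frac{4b^2f}N-mg,\qquad\text{where }\ m=(f+f'')N+\frac{4b^2f}N-4k(f\sin\alpha)' . \tag{14}$$

We claim that $m\ge0$. Direct calculation gives
$$\begin{aligned}
f+f''&=1+3C^2,\\
(f\sin\alpha)'&=(1+C)^2-3(1+C)(1-C)^2\le(1+C)^2,\\
f(f+f'')-(1+C)^4&=2(1-C^2)(1-C+2C^2)\ge0 .
\end{aligned}$$
Applying AM–GM to the first two terms of $m$ gives $m\ge4(b-k)(1+C)^2\ge0$.

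**The boundary terms.** On the arc separating the cells of $p$ and $q$, let $\nu=(\nu_1,\nu_2)$ be the flat unit normal pointing towards the cell of $q$. Along this arc, $q-p$ is tangent to $S$. By conformality, the flat gradient of $g_p-g_q=\langle q-p,X\rangle$ is $(b/N)|pq|\,\nu$.

The outward fluxes of $Y$ from the two cells therefore add up, per unit of flat length, to
$$bf|pq|(3\nu_1^2+\nu_2^2)=bf|pq|(1+2\nu_1^2)\ge2\sqrt2\,bf|pq|\,|\nu_1| .$$
Along the arc, $|\nu_1|$ times flat length is $|d\alpha|$. So the total flux over all arcs is at least $2\sqrt2\,b\int fL\,d\alpha$.

There is no flux at infinity. Indeed, as $|\tau|\to\infty$, both $g$ and $g_\tau$ are $O(e^{-2|\tau|})$, while $N$ and $N_\tau$ are $O(e^{|\tau|})$.

The divergence theorem, together with (14) and $mg\ge0$, now gives
$$\int_0^{2\pi}fL\,d\alpha\le\sqrt2\,b\int_0^{2\pi}f\,l\,d\alpha, \tag{15}$$
where
$$l(\alpha)=\int_{-\infty}^\infty\frac{d\tau}N=\frac{\pi-2\arcsin(kC)}{\sqrt{1-k^2C^2}} .$$

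**The weighted mean of $l$ is at most $\pi$.** Pair $\alpha$ with $\pi-\alpha$, taking $C\ge0$, and let $r=\sqrt{1-k^2C^2}\ge1/\sqrt2$. The two values of $f\cdot(l-\pi)$ add up to
$$\frac2r\Big[\pi(3-C^2)(1-r)-4C\arcsin(kC)\Big]\le\frac{2kC^2}r\Big[\frac{3\pi k}{1+r}-4\Big]\le0 .$$
Here we used $1-r=k^2C^2/(1+r)$, $\arcsin(kC)\ge kC$, and
$$\frac{3\pi k}{1+r}\le\frac{3\pi}{1+\sqrt2}<4 .$$

By (15), some $\alpha$ satisfies $L(\alpha)\le\sqrt2\,\pi b=\frac\pi{\sqrt2}|st|$. This proves Theorem 3. ∎

## 5. Two consequences

In *local routing*, each vertex knows its own position and those of its neighbours. The message carries a header of real numbers, and local computation is unrestricted.

**Corollary 8.** Delaunay graphs in $\mathbb R^d$ admit a randomized local routing algorithm with a header of $O(d)$ real numbers. It reaches the target almost surely, and the expected length of the route is at most $\frac\pi2\sqrt d\,|st|$. No algorithm can guarantee a ratio below $\frac\pi2\sqrt{d-1}$.

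*Proof.* The source samples $\omega$. The header stores $s$, $t$, $\omega$ and the current value of $\theta$. A vertex determines its Voronoi cell from its neighbours, finds the next time at which the guiding curve leaves that cell, and forwards the message across the corresponding facet. Section 2 bounds the expected length, and Theorem 2 gives the lower bound. ∎

In the plane, the expected ratio is below $2.23$. For comparison, the deterministic algorithm of [3] has worst-case ratio at most $3.56$.

For $d\ge3$, a Delaunay graph can have quadratically many edges. Linearly many of them already suffice for bounded stretch.

**Corollary 9.** For every $\varepsilon>0$, the graph $\mathrm{Del}(P)$ has a spanning subgraph with stretch factor at most $(1+\varepsilon)\frac\pi2\sqrt d$ and $O_{d,\varepsilon}(|P|)$ edges. Its weight is $O_{d,\varepsilon}(1)$ times that of a Euclidean minimum spanning tree.

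*Proof.* By Theorem 1, the shortest-path metric of $\mathrm{Del}(P)$ has doubling dimension bounded in terms of $d$. In a metric of bounded doubling dimension, the greedy $(1+\varepsilon)$-spanner has linearly many edges [14] and weight within a constant factor of the minimum spanning tree [5].

The greedy algorithm selects only Delaunay edges. Any other pair is joined by a shortest path consisting of strictly shorter edges, and those are already $(1+\varepsilon)$-spanned when the pair is considered. Finally, $\mathrm{Del}(P)$ contains a Euclidean minimum spanning tree. ∎
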